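\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cb}{\mathcal B}
\newcommand{\ch}{\mathcal H}
\newcommand{\cj}{\mathcal J}
\newcommand{\cl}{\mathcal L}
\newcommand{\co}{\mathcal O}
\newcommand{\cp}{\mathcal P}
\newcommand{\cx}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pl}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\mg}{\mathsf m}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
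\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title[The Bethe formula for diluted ferromagnets]{The Bethe formula and finite size approximation for ferromagnets on sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{viscosity solutions, Bethe free energy, Potts model, random field Ising model, propagation of chaos}
\subjclass[2020]{82B44, 60K35, 05C80, 35D40, 35F21}

\begin{document}

\begin{abstract}
We study ferromagnetic spin systems on sparse Erd\H{o}s--R\'enyi graphs and hypergraphs, among them the Potts model, the random field Ising model and the Ising ferromagnet with many-body interactions. We prove that at every temperature the free energy converges to the largest value of the Bethe functional over the fixed points of the cavity recursion. For these three models the rate is $N^{-1/6}$. The proof characterizes the limit, which need not be differentiable, as the unique viscosity solution of a Hamilton--Jacobi equation on a space of measures. As consequences we obtain propagation of chaos for all but countably many external fields, and we show that the Potts transition is of first order for three or more colors and every mean degree larger than one.
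\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Ferromagnets on sparse random graphs are among the first systems to which the cavity method is applied. The method predicts that the free energy per spin converges to the Bethe functional at a fixed point of a distributional recursion, and that among several fixed points the one with the largest value is selected. For the Ising model in a nonnegative field this was proved in \cite{DM-ising}. There the relevant fixed point is unique, and the free energy is found by integrating its derivative. The argument was extended to general factor models in \cite{DMS}. For the Potts model with $q\ge3$ colors, however, it leaves out a range of parameters in which several fixed points coexist, and the phase transition is expected to lie in that range.

For regular graphs the gap was closed in \cite{DMSS,GSVY,BBC}, by methods which use that all degrees are equal. For nonconstant degrees the closest work is \cite{CH}. It relates the Potts model to an Ising model with fields of both signs, derives a lower bound of Bethe type, and treats strong fields and low temperatures. On a given finite graph, lower bounds by the Bethe partition function go back to \cite{ruozzi1,ruozzi2}. They do not by themselves identify the limit, since one does not know which distributional fixed points are realized on the graph. To our knowledge, the formula for the Erd\H{o}s--R\'enyi graph at all temperatures has remained open for every $q\ge3$. The situation is similar for the random field Ising model and for Ising ferromagnets with many-body interactions. Correlation inequalities are known to exclude replica symmetry breaking in these models \cite{KRZ,chatterjee,BCM}, but this does not tell which fixed point is selected.

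In this work we prove the formula on Erd\H{o}s--R\'enyi graphs and hypergraphs, for a class of models which contains these three as well as all ferromagnets in the sense of Ginibre \cite{ginibre} on a finite abelian group. There is no restriction on the temperature, the mean degree or the number of fixed points.

Our approach comes from mean field control. In \cite{BCC}, Bayraktar, Cecchin and Chakraborty treat the value of an $N$-agent problem as an approximate solution of a first order equation on measures. They obtain a convergence rate by doubling variables, with a penalization built from polynomial moments as in \cite{BIRS}. Their argument needs neither convexity nor a differentiable limit. Both are missing here: the remainder in the usual interpolation has no sign for a ferromagnet, and the limit has corners at first order transitions. We therefore follow their plan, with the free energy of $N$ spins in place of the value of $N$ agents. A moment distance also serves to measure the error in the equation, and it makes the exponent of the rate independent of the number of colors.

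Several other ideas are borrowed. Enriching a sparse model by a measure of cavity fields, which leads to a Hamilton--Jacobi equation, and extending the nonlinearity monotonically, are due to Dominguez and Mourrat in the context of community detection \cite{DM-sbm}; see also \cite{DM-crit}. The use of contact points to obtain concentration comes from \cite{mourrat}. Our upper bound is the cavity computation of \cite{ASS}. Lemmas~\ref{lem:super} and \ref{lem:iter} have counterparts for degraded channels in coding theory \cite{KYMP}. The main new points are that the largest Bethe value is a viscosity subsolution, and that the finite free energy, averaged over a small external field, is an approximate supersolution. Comparing the two gives the lower bound that was missing.

We work with the distributional form of the cavity recursion, and we use the independence of the edges. Arbitrary locally tree-like sequences, which are the setting of \cite{DMS}, are not covered. We also do not claim that the exponent $1/6$ is optimal.

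Section~\ref{sec:prelim} contains the assumptions, the examples and the state space. In Section~\ref{sec:limit} we introduce the limiting equation, show that the Bethe value is a subsolution, and prove comparison. Section~\ref{sec:finite} treats the finite system and proves the main result, Theorem~\ref{thm:main}. Propagation of chaos and the Potts transition are the subject of Section~\ref{sec:poc}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The spin system}
Let $S$ be a set with $q\ge2$ elements, one of which is denoted by $o$. We write $\one_s$ for the indicator of $s\in S$, $n=\one_o$, and $\|\cdot\|$ for the supremum norm. For $H:S^m\to\R$, the symbols $\la\cdot\ra_H$, $\Cov_H$ and $\Var_H$ refer to the probability measure proportional to $e^H$. We fix the size $k\ge2$ of the edges.

\begin{assumption}\label{hyp:ferro}
For each $m\ge1$ we are given convex cones $\cj_m^+\subset\cj_m$ of functions on $S^m$. They contain all constants, $n\in\cj_1^+$, and both families are stable under substitutions $J\mapsto J(\sigma_{i_1},\dots,\sigma_{i_m})$ with arbitrary indices. There are a constant $C_0$ and a continuous concave nondecreasing function $\omega$ with $\omega(0)=0$ such that the following hold for all $m$, $H\in\cj_m$ and $s\in S$.
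\begin{enumerate}
\item[(i)] $\Cov_H(f,g)\ge0$ for $f,g\in\cj_m^+$.
\item[(ii)] $|\Cov_H(f,\one_s(\sigma_1))|\le\Cov_H(f,n(\sigma_1))$ for $f\in\cj_m^+$.
\item[(iii)] For $N\le m$ and $\epsilon\in\{-1,1\}^N$, with $\bar n=N^{-1}\sum_{i\le N}n(\sigma_i)$,
\[
\Var_H\Big(\frac1N\sum_{i\le N}\epsilon_i\one_s(\sigma_i)\Big)\le\omega\big(\Var_H(\bar n)\big).
\]
\item[(iv)] If $m\le k$ and $J\in\cj_m$, there is $J^\sharp\in\cj_m^+$ with $J+J^\sharp\in\cj_m^+$ and $\|J^\sharp\|\le C_0\|J\|$.
\end{enumerate}
\end{assumption}

\begin{assumption}\label{hyp:disorder}
The site term $\xi$ is a random element of $\cj_1$ with $\E\|\xi\|^2<\infty$. The interaction $K$ is a random element of a compact set $\mathcal K$ of functions $S^k\to[1-\rho,1]$ whose logarithms belong to $\cj_k$, where $0<\rho<1$. The law of $K$ is invariant under permutations of its arguments.
\end{assumption}

Both assumptions are in force throughout. Given a mean degree $t\ge0$, draw a Poisson number of edges with mean $tN/k$. Each edge $e$ is uniform in $\{1,\dots,N\}^k$ and carries a copy $K_e$ of $K$, and each site carries a copy $\xi_i$ of $\xi$. All choices are independent. We are interested in $N^{-1}\E\log Z_N$, where
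\begin{equation}\label{eq:Z}
Z_N=\sum_{\sigma\in S^N}\prod_{i\le N}e^{\xi_i(\sigma_i)}\prod_eK_e(\sigma_{e_1},\dots,\sigma_{e_k}).
\end{equation}

\begin{remark}\label{rem:ER}
Requiring $K\le1$ is only a normalization. For $k=2$, this multigraph can be coupled with $G(N,t/N)$ so that the expected number of differing edges is bounded. Passing to $G(N,t/N)$ thus changes the free energy by $O(1/N)$.
\end{remark}

\begin{proposition}\label{prop:examples}
Assumption~\ref{hyp:ferro} holds in the following cases.
\begin{enumerate}
\item[(a)] $S$ is a finite abelian group, $o=0$, and $\cj_m=\cj_m^+$ is generated by the constants and the real parts of the characters of $S^m$.
\item[(b)] $\cj_m=\cj_m^+$ is generated by the constants, the $\one_{\{\sigma_i=\sigma_j\}}$ and the $n(\sigma_i)$.
\item[(c)] $S=\{-1,1\}$, $o=1$, $\cj_m$ consists of the supermodular functions, and $\cj_m^+$ of the nondecreasing supermodular functions.
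\end{enumerate}
One can take $\omega(v)=v$ in (b), in (c), and in (a) when $q=2$.
\end{proposition}

Case (a) includes the clock and Ashkin--Teller ferromagnets and, for $q=2$, the Ising ferromagnets with $k$-body interactions. Case (b) is the Potts model. In case (c) every function of one spin belongs to $\cj_1$, so it includes the Ising model in any square integrable random field.

\begin{proof}
When $q=2$, (ii) and (iii) with $\omega(v)=v$ follow from (i), because $\one_s$ equals $n$ or $1-n$. In case (c), (i) is the FKG inequality \cite{FKG}, and (iv) holds with $J^\sharp=2\|J\|\sum_in(\sigma_i)$.

In case (a), (i) is Ginibre's inequality \cite{ginibre}, and (iv) holds with $J^\sharp=0$. The functions in $\cj_m$ are even, so $\Cov_H(f,\im\chi(\sigma_1))=0$ for every character $\chi$ of $S$. Now (ii) follows from (i) and the expansion $\one_s=q^{-1}\sum_\chi\overline{\chi(s)}\chi$.

For (iii) it suffices to show that the left side tends to zero along any sequence of systems and signs with $\Var_H(\bar n)\to0$, and to take for $\omega$ a concave majorant. Fix $\chi$ and put $z=N^{-1}\sum_{i\le N}\chi(\sigma_i)^{\epsilon_i}$. For $r=1,2$, both $\re z^r$ and $(q\bar n)^r-\re z^r$ lie in $\cj_m$. Hence (i) gives $\Var_H(\re z^r)\le q^{2r}\Var_H(\bar n^r)\to0$. Every limit law of $z$ is therefore carried by a set $\{ae^{i\vartheta},ae^{-i\vartheta}\}$ with $a\ge0$ and $\vartheta\in[0,\pi]$. Since $e^H$ is positive definite, $\la\re z^r\ra_H\ge0$ for all $r\ge1$. Thus $a^r\cos r\vartheta\ge0$ for all $r$, which forces $a=0$ or $\vartheta=0$. So $\im z=N^{-1}\sum\epsilon_i\im\chi(\sigma_i)$ tends to zero in mean square. By (i), the variance of $N^{-1}\sum\epsilon_i\re\chi(\sigma_i)$ is at most $\Var_H(\re z)$. The expansion of $\one_s$ now gives (iii).

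The cones in (b) are contained in those of (a) for $S=\Z_q$, so only the choice of $\omega$ needs proof. We use the random cluster representation, with a ghost site of color $o$ \cite{grimmett}. Let $c_{ij}$ be the covariance of the events that $i$, respectively $j$, is connected to the ghost. It is nonnegative by the FKG inequality. Let $p_{ij}$ be the probability that $i$ and $j$ are connected to each other and not to the ghost. Conditioning on the clusters gives
\[
\Cov_H(\one_s(\sigma_i),\one_s(\sigma_j))=(n(s)-q^{-1})^2c_{ij}+q^{-1}(1-q^{-1})p_{ij}.
\]
This is nonnegative, and largest for $s=o$. Hence (iii) holds with $\omega(v)=v$.
\end{proof}

\subsection{State space}
\begin{definition}
An exact message is the law $x\in\cp(S)$ of $\sigma_1$ under some $H\in\cj_m$. The set $\cx$ of messages is the closure of the set of exact messages. The laws $x,x'$ of $\sigma_1$ under $H$ and $H+f$, with $f\in\cj_m^+$, form an ordered pair. A continuous function $F$ on $\cx$ is increasing if $F(x)\le F(x')$ for all ordered pairs. For $\mu,\mu'\in\cp(\cx)$ we write $\mu\preceq\mu'$ if $\la\mu,F\ra\le\la\mu',F\ra$ for all increasing $F$.
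\end{definition}

The relation $\preceq$ is transitive, and it is stable under mixtures and weak limits. Letting $B\to\infty$ in $H+Bn(\sigma_1)$ shows that the point mass at $o$ is a message, which we call $\top$, and that $\mu\preceq\delta_\top$ for every $\mu$. Integrating Assumption~\ref{hyp:ferro}(ii) along $H+af$ gives
\begin{equation}\label{eq:pair}
\|x'-x\|\le x'(o)-x(o)\qquad\text{for every ordered pair}.
\end{equation}
Consequently $x(o)\pm F(x)$ is increasing whenever $F$ is $1$-Lipschitz. Writing $\mg(\mu)=\int x(o)\,\mu(dx)$, we obtain for such $F$
\begin{equation}\label{eq:order}
|\la\mu'-\mu,F\ra|\le\mg(\mu')-\mg(\mu)\qquad\text{if }\mu\preceq\mu'.
\end{equation}
In particular, monotone sequences converge weakly.

\begin{notation}
We extend $K$ multilinearly to $\cp(S)^k$. Let $\cl\subset[1-\rho,1]^S$ be the compact set formed by the functions $K(\cdot,x_2,\dots,x_k)$, with $K\in\mathcal K$ and $x_j\in\cx$, and by the functions $1-a(1-n)$, with $a\in[0,\rho]$. We call its elements fields. For $M>0$, let $\co_M$ be the set of pairs $(t,h)$, where $t\ge0$, $h$ is a nonnegative measure on $\cl$ of mass $|h|$, and $t+|h|\le M$. It is compact for the weak topology. We set
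\begin{gather*}
Q(\mu_1,\dots,\mu_k)=\E\int\log K(x_1,\dots,x_k)\prod_j\mu_j(dx_j),\qquad Q(\mu)=Q(\mu,\dots,\mu),\\
G_\mu(\ell)=\int\log(x\cdot\ell)\,\mu(dx),\qquad\ell\in\cl.
\end{gather*}
Finally, $L(\mu)$ is the law of $K(\cdot,x_2,\dots,x_k)$ when the $x_j$ are independent with law $\mu$.
\end{notation}

\begin{remark}\label{rem:exact}
Let $x_2,\dots,x_k$ be exact. Multiplying a Gibbs weight by $K(\sigma_i,x_2,\dots,x_k)$ has the same effect on the original spins as adjoining $k-1$ disjoint systems and joining their first spins to site $i$ by the term $\log K$. The resulting Hamiltonian is again in some $\cj_m$. The fields $1-a(1-n)$ have logarithms in $\cj_1$. The inequalities that we derive from Assumption~\ref{hyp:ferro} are continuous in the messages, so we prove them for exact messages, by means of this construction.
\end{remark}

The form $Q$ is symmetric, and $\la L(\nu),G_\mu\ra=Q(\mu,\nu,\dots,\nu)$. Hence
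\begin{equation}\label{eq:Qdiff}
\frac{Q(\mu)-Q(\nu)}k=\int_0^1\big\la L(r\mu+(1-r)\nu),G_\mu-G_\nu\big\ra\,dr\le\max_\cl(G_\mu-G_\nu).
\end{equation}
We make no convexity assumption on $Q$. The following property takes its place.

\begin{lemma}\label{lem:super}
If $\mu\preceq\mu'$ and $\nu\preceq\nu'$, then $Q(\mu'-\mu,\nu'-\nu,\mu_3,\dots,\mu_k)\ge0$ for all $\mu_3,\dots,\mu_k\in\cp(\cx)$. If $\mu_B$ is nondecreasing in a real random variable $B$, then $\E Q(\mu_B)\ge Q(\E\mu_B)$.
\end{lemma}

\begin{proof}
Let $x_a$ and $y_b$, with $a,b\in[0,1]$, be the messages of $H_1+af_1$ and $H_2+bf_2$, where $f_1,f_2$ belong to the cones $\cj^+$. Join these two systems and those of $x_3,\dots,x_k$ by $\log K$. The log partition function of the joined system differs from $\log K(x_a,y_b,x_3,\dots,x_k)$ by a function of $a$ plus a function of $b$. Therefore
\[
\pl_a\pl_b\log K(x_a,y_b,x_3,\dots,x_k)=\Cov(f_1,f_2)\ge0.
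\]
So for each ordered pair $(y,y')$, the function $x\mapsto\log K(x,y',\dots)-\log K(x,y,\dots)$ is increasing. This says that $y\mapsto\int\log K(x,y,\dots)\,(\mu'-\mu)(dx)$ is increasing, and the first claim follows.

Let $\bar\mu=\E\mu_B$ and let $B'$ be an independent copy of $B$. Exponents will denote repeated arguments. For $2\le j\le k$, the difference $\E Q(\mu_B^{j},\bar\mu^{k-j})-\E Q(\mu_B^{j-1},\bar\mu^{k-j+1})$ equals
\[
\tfrac12\E\big[Q(\mu_B-\mu_{B'},\mu_B^{j-1},\bar\mu^{k-j})-Q(\mu_B-\mu_{B'},\mu_{B'}^{j-1},\bar\mu^{k-j})\big].
\]
Changing the $j-1$ middle arguments one at a time, we see from the first claim that this is nonnegative. It remains to sum over $j$.
\end{proof}

We use two quantities built from moments, modeled on those of \cite{BIRS,BCC}. For a multi-index $\alpha\in\Z_{\ge0}^S$ let $b_\alpha(x)=\frac{|\alpha|!}{\alpha!}x^\alpha$. For $\mu,\nu\in\cp(\cx)$ and measures $h,g$ on $\cl$, put
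\[
d(\mu,\nu)=\sum_\alpha\rho^{|\alpha|}|\la\mu-\nu,b_\alpha\ra|,\qquad
\hat d(h,g)=\sum_\alpha2^{-|\alpha|}\la h-g,\ell^\alpha\ra^2.
\]
Both are weakly continuous and vanish only on the diagonal. Since $\log(x\cdot\ell)=-\sum_{\alpha\ne0}|\alpha|^{-1}(1-\ell)^\alpha b_\alpha(x)$, we have, using also \eqref{eq:Qdiff},
\begin{equation}\label{eq:Lip}
\|G_\mu-G_\nu\|\le d(\mu,\nu),\qquad|Q(\mu)-Q(\nu)|\le k\,d(\mu,\nu).
\end{equation}
On $\cp(S)$ the partial derivatives of $b_\alpha$ lie in $[0,|\alpha|]$, so $b_\alpha$ is $q|\alpha|$-Lipschitz.

\section{The limiting problem}\label{sec:limit}

\subsection{Cavity recursion}
Let $\Pi_h$ be a Poisson process on $\cl$ with intensity $h$, independent of $\xi$, and let $w(s)=e^{\xi(s)}\prod_{\ell\in\Pi_h}\ell(s)$. Define
\[
\psi(h)=\E\log\sum_sw(s),\qquad T(h)=\text{the law of }\frac{w}{\sum_sw(s)}\in\cp(\cx).
\]
Expanding in the number of points shows that $\psi$ and $T$ are weakly continuous. Differentiating the series term by term gives $\frac d{dr}\psi(h_r)=\la\dot h_r,G_{T(h_r)}\ra$ along any polynomial curve of nonnegative measures.

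\begin{definition}
The cavity map and the Bethe functional are
\[
\Gamma_{t,h}(\mu)=T(h+tL(\mu)),\qquad\cb_{t,h}(\mu)=\psi(h+tL(\mu))-t\,\frac{k-1}k\,Q(\mu).
\]
The Bethe value is
\begin{equation}\label{eq:V}
V(t,h)=\max\big\{\cb_{t,h}(\mu):\mu\in\cp(\cx),\ \Gamma_{t,h}(\mu)=\mu\big\}.
\end{equation}
A fixed point attaining the maximum is called optimal. A superscript $B\ge0$, as in $V^B$, means that $\xi$ is replaced by $\xi+Bn$.
\end{definition}

The prediction for \eqref{eq:Z} is $V(t,0)$. We also need a version in which a fraction $\theta\in[0,1]$ of the spins is frozen at $o$. With $g=h+tL(\mu)$, let
\begin{align*}
\Gamma_{t,h,\theta}(\mu)&=(1-\theta)T(g)+\theta\delta_\top,\\
\cb_{t,h,\theta}(\mu)&=(1-\theta)\psi(g)+\theta\la g,G_{\delta_\top}\ra-t\,\frac{k-1}k\,Q(\mu).
\end{align*}

\begin{lemma}\label{lem:iter}
Write $\Gamma=\Gamma_{t,h,\theta}$ and $\cb=\cb_{t,h,\theta}$. If $\mu\preceq\Gamma\mu$, then $\Gamma$ has a fixed point $\nu\succeq\mu$ with $\cb(\nu)\ge\cb(\mu)$. If $\Gamma\mu\preceq\mu$, then it has a fixed point $\nu\preceq\mu$, again with $\cb(\nu)\ge\cb(\mu)$.
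\end{lemma}

\begin{proof}
The map $\Gamma$ preserves the order. To see this, condition on everything except the incoming messages. When one of them moves along an ordered pair, so does the outgoing message, by Remark~\ref{rem:exact}. An increasing function of the outgoing message is thus increasing in each incoming one, and we may change their laws one at a time.

Let $\mu'=\Gamma\mu$ and $\mu_r=(1-r)\mu+r\mu'$. Then
\[
\frac d{dr}\cb(\mu_r)=t(k-1)\,Q(\Gamma\mu_r-\mu_r,\ \mu'-\mu,\ \mu_r,\dots,\mu_r).
\]
If $\mu\preceq\mu'$, then $\mu_r\preceq\mu'\preceq\Gamma\mu_r$. If $\mu'\preceq\mu$, both relations are reversed. In either case the derivative is nonnegative by Lemma~\ref{lem:super}. The iterates of $\mu$ therefore form a monotone sequence along which $\cb$ does not decrease. By \eqref{eq:order} they converge, and the limit is a fixed point.
\end{proof}

Starting from $\delta_\top$ shows that fixed points exist. By compactness and continuity, the maximum in \eqref{eq:V} is attained, and $V^B(t,h)$ is locally bounded and upper semicontinuous in $(t,h,B)$. Also $V(0,h)=\psi(h)$.

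\subsection{The equation and its test functions}
For $f\in C(\cl)$ define
\[
\ch(f)=\min_{\nu\in\cp(\cx)}\max_{\ell\in\cl}\Big\{f(\ell)-G_\nu(\ell)+\frac{Q(\nu)}k\Big\}.
\]
This Hamiltonian is nondecreasing and commutes with the addition of constants. By \eqref{eq:Qdiff}, $\ch(G_\mu)=Q(\mu)/k$. We study the equation
\begin{equation}\label{eq:HJ}
\pl_tu-\ch(D_hu)=0\quad\text{on }\co_M\cap\{t>0\},\qquad u(0,\cdot)=\psi.
\end{equation}

\begin{definition}
A test function is a function $\vp$ on $\co_M$ for which there are continuous maps $\pl_t\vp:\co_M\to\R$ and $D_h\vp:\co_M\to C(\cl)$ such that the derivative of $\vp$ along any segment from $(t,h)$ to $(t',h')$ is $(t'-t)\pl_t\vp+\la h'-h,D_h\vp\ra$.

A bounded upper semicontinuous $u$ is a subsolution with error $r\ge0$ if $\pl_t\vp-\ch(D_h\vp)\le r$ at every point with $t>0$ where $u-\vp$ is maximal over $\co_M$, for every test function $\vp$. A bounded lower semicontinuous $u$ is a supersolution with error $r$ if $\pl_t\vp-\ch(D_h\vp)\ge-r$ at every such point of minimum. We omit the error when it is zero. A viscosity solution is both a subsolution and a supersolution, and equals $\psi$ at $t=0$.
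\end{definition}

No other boundary condition is needed, because the directions $(-1,\delta_\ell)$ do not leave $\co_M$ when $t>0$.

\begin{lemma}\label{lem:tangent}
Let $t>0$, $\mu\in\cp(\cx)$ and $a\in\R$. Suppose that for every $\ell\in\cl$, as $s\downarrow0$,
\begin{equation}\label{eq:tangent}
u(t-s,h+s\delta_\ell)-u(t,h)\ge s\,(G_\mu(\ell)-a)+o(s).
\end{equation}
If $u-\vp$ is maximal at $(t,h)$, then $\pl_t\vp-\ch(D_h\vp)\le a-Q(\mu)/k$ there. The same holds at a minimum, with both inequalities reversed.
\end{lemma}

\begin{proof}
At a maximum, \eqref{eq:tangent} gives $D_h\vp-\pl_t\vp\ge G_\mu-a$ on $\cl$. Apply $\ch$ to both sides. The other case is symmetric.
\end{proof}

\subsection{The Bethe value}
A fixed point may disappear when the parameters change. The next proof shows that a suitable optimal one persists. We write the change of parameters as an increase followed by a decrease, and apply Lemma~\ref{lem:iter} twice.

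\begin{proposition}\label{prop:sub}
$V$ is a subsolution of \eqref{eq:HJ}.
\end{proposition}

\begin{proof}
Fix $(t,h)\in\co_M$ with $t>0$. The optimal fixed points form a compact set, and we choose one, $\mu$, for which $\mg(\mu)$ is largest. By Lemma~\ref{lem:tangent}, it suffices to prove \eqref{eq:tangent} for $u=V$ with $a=Q(\mu)/k$. Fix $\ell\in\cl$ and $0<s<\min(t,1)$. If $|g'|=s$, then $T(g+g')\ge e^{-s}T(g)\ge(1-s)T(g)$ as measures. Hence
\begin{equation}\label{eq:freeze}
T(g+g')\preceq(1-s)T(g)+s\delta_\top.
\end{equation}

\emph{Step 1: Going up.} Taking $g'=sL(\mu)$ in \eqref{eq:freeze} gives $\mu\preceq\Gamma_{t-s,h,s}(\mu)$. By Lemma~\ref{lem:iter}, $\Gamma_{t-s,h,s}$ has a fixed point $\mu_s\succeq\mu$ with
\begin{equation}\label{eq:up}
\cb_{t-s,h,s}(\mu_s)\ge\cb_{t-s,h,s}(\mu).
\end{equation}
Any limit point of $\mu_s$ as $s\downarrow0$ is a fixed point of $\Gamma_{t,h}$ which dominates $\mu$, and it is optimal by \eqref{eq:up}. By \eqref{eq:order} and the choice of $\mu$, it equals $\mu$. So $\mu_s\to\mu$.

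\emph{Step 2: Going down.} Taking $g'=s\delta_\ell$ in \eqref{eq:freeze} gives $\Gamma_{t-s,h+s\delta_\ell}(\mu_s)\preceq\mu_s$. Lemma~\ref{lem:iter} then yields $V(t-s,h+s\delta_\ell)\ge\cb_{t-s,h+s\delta_\ell}(\mu_s)$.

\emph{Step 3: Expansion.} Together with \eqref{eq:up}, this shows that $V(t-s,h+s\delta_\ell)-V(t,h)$ is at least
\[
\big[\cb_{t-s,h+s\delta_\ell,0}(\mu_s)-\cb_{t-s,h,s}(\mu_s)\big]+\big[\cb_{t-s,h,s}(\mu)-\cb_{t,h,0}(\mu)\big].
\]
The partial derivatives of $\cb_{\tau,h+b\delta_\ell,\theta}(\nu)$ in $\tau,b,\theta$ are jointly continuous in $(\tau,b,\theta,\nu)$. Since $\mu_s\to\mu$, the two brackets are $s(\pl_b\cb-\pl_\theta\cb)+o(s)$ and $s(\pl_\theta\cb-\pl_\tau\cb)+o(s)$, with all derivatives taken at $(t,0,0,\mu)$. Because $\mu$ is a fixed point, $\pl_b\cb=G_\mu(\ell)$ and $\pl_\tau\cb=Q(\mu)-\frac{k-1}kQ(\mu)=Q(\mu)/k$. This proves \eqref{eq:tangent}.
\end{proof}

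\subsection{Comparison}
\begin{proposition}\label{prop:comp}
Let $u$ be a subsolution with error $r$ and $v$ a supersolution with error $r'$. Then
\[
u-v\le\max_{|h|\le M}(u-v)(0,h)+M(r+r')\qquad\text{on }\co_M.
\]
\end{proposition}

\begin{proof}
Fix $\kappa>r+r'$. For $\ep>0$, let $(\bar t,\bar h,\bar s,\bar g)$ maximize
\[
\Phi(t,h,s,g)=u(t,h)-v(s,g)-\kappa t-\frac1{2\ep}\big(\hat d(h,g)+(t-s)^2\big)
\]
over the compact set $\co_M\times\co_M$. Freezing either pair of variables produces a test function. At the maximum point, both test functions have the measure derivative
\[
p(\ell)=\frac1\ep\sum_\alpha2^{-|\alpha|}\la\bar h-\bar g,\ell^\alpha\ra\,\ell^\alpha,
\]
a uniformly convergent series. If $\bar t>0$ and $\bar s>0$, then
\[
\kappa+\frac{\bar t-\bar s}\ep-\ch(p)\le r,\qquad\frac{\bar t-\bar s}\ep-\ch(p)\ge-r',
\]
which contradicts the choice of $\kappa$. So $\min(\bar t,\bar s)=0$. As $u$ and $v$ are bounded, $\hat d(\bar h,\bar g)+(\bar t-\bar s)^2=O(\ep)$. Along a sequence $\ep\to0$, both points therefore converge to the same point $(0,h_0)$. By semicontinuity,
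\[
\max_{\co_M}(u-v-\kappa t)\le\limsup\,\max\Phi\le(u-v)(0,h_0).
\]
Now let $\kappa\downarrow r+r'$.
\end{proof}

\section{The finite system}\label{sec:finite}

\subsection{Enriched free energy and basic estimates}
For $(t,h)\in\co_M$ and $B\ge0$, multiply the weight of $\sigma$ in \eqref{eq:Z} by
\[
\prod_{i\le N}\Big(e^{Bn(\sigma_i)}\prod_{\ell\in\Pi_h^i}\ell(\sigma_i)\Big),
\]
where the $\Pi_h^i$ are independent copies of $\Pi_h$. Let $u^N(t,h,B)$ be $N^{-1}\E\log Z_N$ for this system, and let $\la\cdot\ra$ be its Gibbs average. We denote by $x_i\in\cx$ the Gibbs marginal of $\sigma_i$, and set
\[
\hat\mu^N=\frac1N\sum_{i\le N}\delta_{x_i},\qquad\mu^N=\E\hat\mu^N,\qquad v_N=\la\bar n^2\ra-\la\bar n\ra^2.
\]
Differentiating the Poisson weights gives
\begin{equation}\label{eq:der}
\pl_tu^N=\frac1k\,\E\log\la K(\sigma_{i_1},\dots,\sigma_{i_k})\ra,\qquad D_hu^N=G_{\mu^N},
\end{equation}
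where $K$ and the uniform indices $i_1,\dots,i_k$ are new and independent. Moreover $\pl_Bu^N=\E\la\bar n\ra\in(0,1)$ and $\pl_B^2u^N=N\E v_N$. All these functions are continuous in $(t,h,B)$. The measure $\mu^N$ is nondecreasing in $B$, and $u^N(0,h,0)=\psi(h)$. Constants $C$ may change from line to line, and they depend only on $M$, $k$, $q$, $\rho$, $C_0$ and $\E\|\xi\|^2$.

\begin{lemma}\label{lem:factor}
For every realization of the disorder, every $W:S^N\to\R$ and all $s,s_1,\dots,s_r\in S$,
\begin{gather}
\frac1N\sum_j|\Cov(W,\one_s(\sigma_j))|\le\|W\|\,\omega(v_N)^{1/2},\label{eq:cov}\\
\frac1{N^r}\sum_{i_1,\dots,i_r}\Big|\Big\la\prod_{a\le r}\one_{s_a}(\sigma_{i_a})\Big\ra-\prod_{a\le r}x_{i_a}(s_a)\Big|\le r\,\omega(v_N)^{1/2}.\label{eq:factor}
\end{gather}
\end{lemma}

\begin{proof}
For suitable signs, the left side of \eqref{eq:cov} is the covariance of $W$ with $N^{-1}\sum\epsilon_j\one_s(\sigma_j)$. Apply the Cauchy--Schwarz inequality and Assumption~\ref{hyp:ferro}(iii), using Remark~\ref{rem:exact}. For \eqref{eq:factor}, split off one factor at a time by \eqref{eq:cov}.
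\end{proof}

A configuration $\zeta$ is a possible value of the disorder, viewed as a finite multiset of site terms $(i,\xi_i)$, edges $(e,K_e)$ and fields $(i,\ell)$. Give weight $\|\xi_i\|$ to a site term and weight one to any other term. Let $\dist(\zeta,\zeta')$ be the total weight of the symmetric difference. For $\delta>0$, let $\eta(\zeta)\ge0$ be the increase of $\la\bar n\ra$ when $B$ is replaced by $B+\delta$.

\begin{lemma}\label{lem:stable}
The marginals $x_i,x_i'$ of two configurations $\zeta,\zeta'$ satisfy
\begin{equation}\label{eq:stable}
\frac1N\sum_i\|x_i-x_i'\|\le\eta(\zeta)+\eta(\zeta')+\frac{C}{\delta N}\dist(\zeta,\zeta').
\end{equation}
Consequently
\begin{equation}\label{eq:conc}
\E\,d(\hat\mu^N,\mu^N)\le C\Big(\E\eta+\frac1{\delta\sqrt N}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Represent the fields of both configurations as in Remark~\ref{rem:exact}. Include all the auxiliary systems in both Hamiltonians $H$ and $H'$, leaving a system disconnected when its field is absent. Then $H$ and $H'$ consist of a common part $H_0$ and of terms $J_a$, indexed by the symmetric difference, each involving at most $k$ spins. Put
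\[
H''=H_0+\sum_a(J_a+J_a^\sharp).
\]
By Assumption~\ref{hyp:ferro}(iv), $H''-H$ and $H''-H'$ belong to a cone $\cj^+_m$, and their norms are at most $D=C\dist(\zeta,\zeta')$. Convexity of the log partition function in $B$ gives
\[
\la\bar n\ra_{H''}\le\frac1{\delta N}\log\la e^{\delta N\bar n}\ra_{H''}
\le\frac1{\delta N}\log\la e^{\delta N\bar n}\ra_H+\frac{2D}{\delta N}
\le\la\bar n\ra_H+\eta(\zeta)+\frac{2D}{\delta N}.
\]
By \eqref{eq:pair}, the marginals $x_i''$ of $H''$ satisfy $N^{-1}\sum\|x_i''-x_i\|\le\eta(\zeta)+2D/(\delta N)$. The same holds for $\zeta'$, and \eqref{eq:stable} follows.

Let $F$ be $1$-Lipschitz and $A(\zeta)=\la\hat\mu^N,F\ra$. With the constant of \eqref{eq:stable}, define
\[
\Psi(\zeta)=\inf_{\zeta'}\Big\{A(\zeta')+\eta(\zeta')+\frac C{\delta N}\dist(\zeta,\zeta')\Big\}.
\]
This is a partial infimum of a Borel function, hence universally measurable. It is $C/(\delta N)$-Lipschitz for $\dist$, and $|\Psi-A|\le\eta$ by \eqref{eq:stable}. Split the edges into $N$ independent Poisson processes with $t/k$ points each on average. With the $\xi_i$ and the $\Pi_h^i$, this gives $3N$ independent inputs. Resampling one of them moves $\zeta$ by a distance whose second moment is at most $C$. By the Efron--Stein inequality, $\Var\Psi\le C/(\delta^2N)$. Thus
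\[
\E|A-\E A|\le2\E\eta+\frac C{\delta\sqrt N}.
\]
Apply this to each $b_\alpha$. Since $\sum_\alpha|\alpha|\rho^{|\alpha|}<\infty$, we obtain \eqref{eq:conc}.
\end{proof}

For the rest of this section we take $\delta=N^{-1/3}$ and define
\[
R_N(t,h,B)=\pl_Bu^N(t,h,B+\delta)-\pl_Bu^N(t,h,B)+N^{-1/6}+\omega\big(N^{-1}\pl_B^2u^N(t,h,B)\big)^{1/2}.
\]
By \eqref{eq:der}, \eqref{eq:factor} and Jensen's inequality, $\pl_tu^N$ is within $C\omega(\E v_N)^{1/2}$ of $\E Q(\hat\mu^N)/k$. With \eqref{eq:Lip} and \eqref{eq:conc}, this gives
\begin{equation}\label{eq:approx}
\Big|\pl_tu^N-\frac{Q(\mu^N)}k\Big|+\E\,d(\hat\mu^N,\mu^N)\le CR_N.
\end{equation}
The function $\pl_Bu^N$ is nondecreasing in $B$ with values in $[0,1]$. Hence, for every $\ep>0$,
\begin{equation}\label{eq:average}
\frac1\ep\int_0^\ep R_N\,dB\le\frac{N^{-1/3}}\ep+N^{-1/6}+\omega\Big(\frac1{\ep N}\Big)^{1/2}.
\end{equation}

The last ingredient is the cavity computation. Fix $(t,h)$, and put
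\[
t_N=t\Big(\frac N{N+1}\Big)^{k-1},\qquad a_N(B)=(N+1)u^{N+1}(t,h,B)-Nu^N(t,h,B).
\]

\begin{lemma}\label{lem:cavity}
We have $|a_N(B)|\le C+B$. Suppose that along a subsequence the systems with parameters $(t_N,h,B)$ satisfy $\E v_N\to0$ and $\E\,d(\hat\mu^N,\mu)\to0$, for some $\mu\in\cp(\cx)$. Then $\Gamma^B_{t,h}(\mu)=\mu$, and $a_N(B)\to\cb^B_{t,h}(\mu)$ along this subsequence.
\end{lemma}

\begin{proof}
Start from the system on $N$ sites with parameters $(t_N,h,B)$. Raising $t_N$ to $t$ adds a Poisson number of edges, with mean $(t-t_N)N/k\to t(k-1)/k$. To obtain instead the system on $N+1$ sites with parameters $(t,h,B)$, we add a site with its own $\xi$ and $\Pi_h$. We also add a Poisson number of edges containing it exactly once, with mean $t_N$, and a Poisson number containing it more than once, with mean $O(1/N)$. In both constructions the old sites in the new edges are independent and uniform.

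The logarithm of either ratio of partition functions is bounded in absolute value by $C$ times the number of new edges and fields, plus $\log q+B+\|\xi\|$ in the second construction. This bounds $a_N$ and gives uniform integrability. We may therefore discard the edges of the last kind, and condition on the number of new edges, their interactions, and the new $\xi$ and $\Pi_h$.

The two ratios and the marginal of the new spin are then continuous functions of the joint Gibbs law of finitely many uniformly chosen old spins. By \eqref{eq:factor} and the hypotheses, this joint law converges in distribution to a product of independent samples from $\mu$. The expected logarithms of the two ratios thus tend to $t\frac{k-1}kQ(\mu)$ and $\psi^B(h+tL(\mu))$. So $a_N(B)\to\cb^B_{t,h}(\mu)$, and the law of the marginal of the new spin tends to $\Gamma^B_{t,h}(\mu)$.

Adding the new site with $D$ edges reweights the old spins by a function $W$ with $\|W\|/\la W\ra\le(1-\rho)^{-D}$. By \eqref{eq:cov}, the marginal of a uniformly chosen old spin changes by $o(1)$ in probability, so its law still tends to $\mu$. The $N+1$ sites are exchangeable, and hence $\Gamma^B_{t,h}(\mu)=\mu$.
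\end{proof}

\subsection{Convergence to the Bethe value}

\begin{theorem}\label{thm:main}
Let $r_N=N^{-1/6}+\omega(N^{-5/6})^{1/2}$. For every $M>0$ there is a constant $C_M$ such that
\begin{equation}\label{eq:main}
\sup_{(t,h)\in\co_M}|u^N(t,h,0)-V(t,h)|\le C_M\,r_N.
\end{equation}
In particular, for the model \eqref{eq:Z},
\[
\lim_{N\to\infty}\frac1N\E\log Z_N=\max\big\{\cb_{t,0}(\mu):\mu\in\cp(\cx),\ \Gamma_{t,0}(\mu)=\mu\big\}.
\]
Moreover, $V$ is the unique viscosity solution of \eqref{eq:HJ}.
\end{theorem}

\begin{remark}\label{rem:potts}
When $\omega(v)=v$ we have $r_N\le2N^{-1/6}$. Consider for instance the Potts model on $G(N,t/N)$, with Hamiltonian $\beta\sum_{i\sim j}\one_{\{\sigma_i=\sigma_j\}}+B\sum_in(\sigma_i)$ and $\beta,B\ge0$. Its messages are $x=zn+(1-z)/q$ with $z\in[0,1]$, and $\preceq$ is the stochastic order in $z$. Put $\lambda=(e^\beta-1)/(e^\beta+q-1)$. Let $D$ be Poisson with mean $t$, let $z_1,z_2,\dots$ be independent with law $\mu$, and set
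\[
P_+=e^B\prod_{j\le D}(1+(q-1)\lambda z_j),\qquad P_-=\prod_{j\le D}(1-\lambda z_j).
\]
Up to an error $O(N^{-1/6})$, the free energy is
\[
\frac t2\log\frac{e^\beta+q-1}q+\max_\mu\Big\{\E\log\big(P_++(q-1)P_-\big)-\frac t2\,\E\log\big(1+(q-1)\lambda z_1z_2\big)\Big\}.
\]
The maximum is over the laws $\mu$ on $[0,1]$ for which $(P_+-P_-)/(P_++(q-1)P_-)$ again has law $\mu$. In contrast with \cite{DMS,CH}, no values of $(\beta,B)$ are excluded.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The error $R_N$ need not be small near a phase transition, so we modify $u^N$ in two ways. In Steps 1--3, $\ep=N^{-1/6}$. Define
\[
\underline u^N(t,h)=\frac1\ep\int_0^\ep u^N(t,h,B)\,dB,\qquad
\overline u^N(t,h)=\max_{B\ge0}\Big\{u^N(t,h,B)-\frac{B^2}{2\ep}\Big\}.
\]
Both functions are continuous, and both lie between $u^N(t,h,0)$ and $u^N(t,h,0)+\ep$.

\emph{Step 1: $\underline u^N$ is a supersolution with error $Cr_N$.} Let $\bar\mu$ be the average of $\mu^N$ over $B\in[0,\ep]$. By \eqref{eq:der}, $D_h\underline u^N=G_{\bar\mu}$. By \eqref{eq:approx}, \eqref{eq:average} and the second part of Lemma~\ref{lem:super},
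\[
\pl_t\underline u^N\ge\frac1{k\ep}\int_0^\ep Q(\mu^N)\,dB-Cr_N\ge\frac{Q(\bar\mu)}k-Cr_N.
\]
Lemma~\ref{lem:tangent}, with $a=\pl_t\underline u^N$, gives the claim.

\emph{Step 2: $\overline u^N$ is a subsolution with error $Cr_N$.} Fix $(t,h)$ with $t>0$, and let $B$ attain the maximum. Write $F=u^N(t,h,\cdot)$. Since $F'(0)>0$, we have $B>0$. Hence $F'(B)=B/\ep$ and $F''(B)\le1/\ep$. By convexity and maximality,
\[
\delta F'(B)+\delta F'(B+\delta)\le F(B+2\delta)-F(B)\le2\delta F'(B)+\frac{2\delta^2}\ep.
\]
So $F'(B+\delta)-F'(B)\le2\delta/\ep$, and $R_N(t,h,B)\le3r_N$. The function $u^N(\cdot,\cdot,B)-B^2/(2\ep)$ touches $\overline u^N$ from below at $(t,h)$. Thus \eqref{eq:tangent} holds for $\overline u^N$, with $\mu=\mu^N$ and $a=\pl_tu^N$ taken at $(t,h,B)$. We conclude by Lemma~\ref{lem:tangent} and \eqref{eq:approx}.

\emph{Step 3: The rate and the lower bound.} Apply Proposition~\ref{prop:comp} to $\overline u^N$ and $\underline u^{N'}$, and then exchange $N$ and $N'$. Since $u^N(0,h,0)=\psi(h)$ for every $N$, we obtain
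\[
\sup_{\co_M}|u^N(\cdot,\cdot,0)-u^{N'}(\cdot,\cdot,0)|\le C(r_N+r_{N'}).
\]
Hence $u^N(\cdot,\cdot,0)$ converges uniformly to a continuous function $U$, with error at most $Cr_N$. By Proposition~\ref{prop:sub} we can also compare $V$ with $\underline u^N$. This gives $V\le\underline u^N+Cr_N$, and therefore $V\le U$.

\emph{Step 4: The upper bound.} Now fix $(t,h)$ and a number $\ep>0$ independent of $N$. Since $u^N$ is nondecreasing in $B$, summing the increments $a_N$ gives
\[
U(t,h)\le\limsup_{N\to\infty}\frac1\ep\int_0^\ep a_N(B)\,dB.
\]
Choose a subsequence attaining the upper limit. By \eqref{eq:average}, we may assume that along it $R_N(t_N,h,B)\to0$ for almost every $B\in[0,\ep]$. For such $B$, we have $\E v_N\to0$, because $\omega(v)>0$ for $v>0$ by Assumption~\ref{hyp:ferro}(iii). By \eqref{eq:approx}, Lemma~\ref{lem:cavity} then applies along every further subsequence on which $\mu^N$ converges. So $\limsup a_N(B)\le V^B(t,h)$ along the chosen subsequence. Fatou's lemma yields $U(t,h)\le\sup_{B\le\ep}V^B(t,h)$. Letting $\ep\downarrow0$ and using upper semicontinuity, we get $U\le V$. This proves \eqref{eq:main}.

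\emph{Step 5: Characterization of the limit.} Suppose that $V-\vp$ is minimal at $(t_0,h_0)$ with $t_0>0$. Subtracting $\hat d(h,h_0)+(t-t_0)^2$ from $\vp$ makes the minimum strict and leaves the derivatives at that point unchanged. Minimum points of $\underline u^N-\vp$ then converge to $(t_0,h_0)$, and Step 1 shows that $V$ is a supersolution. It is a subsolution by Proposition~\ref{prop:sub}, and uniqueness follows from Proposition~\ref{prop:comp}.
\end{proof}

\section{Propagation of chaos and the Potts transition}\label{sec:poc}

We now fix $t>0$ and describe the Gibbs measure with $h=0$. Theorem~\ref{thm:main} applies with $\xi+Bn$ in place of $\xi$. So $V^B(t,0)$ is convex in $B$, and it is differentiable outside a countable set. The additional hypothesis of the next theorem holds for the Potts model and whenever $q=2$.

\begin{theorem}\label{thm:poc}
Assume that $x\mapsto x(o)$ is injective on $\cx$, and let $B>0$ be a point of differentiability of $V^B(t,0)$. There is an optimal fixed point $\mu^*$ of $\Gamma^B_{t,0}$ such that, for every $r$, the Gibbs law of $(\sigma_1,\dots,\sigma_r)$ converges in distribution to $x_1\otimes\dots\otimes x_r$, where the $x_j$ are independent with law $\mu^*$.
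\end{theorem}

\begin{proof}
Take any sequence of mean degrees $\tau_N\to t$. Write $F(b)=V^b(t,0)$ and, for $0<\delta<B/2$,
\[
\Delta(\delta)=\frac{F(B+2\delta)-F(B+\delta)}\delta-\frac{F(B-\delta)-F(B-2\delta)}\delta.
\]
By differentiability, $\Delta(\delta)\to0$ as $\delta\downarrow0$. Adding the fields $h$ changes $u^N$ by at most $C|h|$, so convexity gives
\begin{equation}\label{eq:jump}
\limsup_N\sup_{|h|\le s}\big[\pl_Bu^N(\tau_N,h,B+\delta)-\pl_Bu^N(\tau_N,h,B-\delta)\big]\le\Delta(\delta)+\frac{Cs}\delta.
\end{equation}
At $h=0$, \eqref{eq:conc} and \eqref{eq:jump} show that $\E\,d(\hat\mu^N,\mu^N)\to0$. Let $\tilde\eta$ be the increase of $\la\bar n\ra$ between $B-\delta$ and $B+\delta$. Convexity gives $\la\exp(\delta N|\bar n-\la\bar n\ra|)\ra\le2e^{\delta N\tilde\eta}$. By Jensen's inequality, $v_N\le\tilde\eta+\log2/(\delta N)$, and hence $\E v_N\to0$.

Let $\mu$ be a limit point of $\mu^N$ at $h=0$, and let $\ell\in\cl$. For $s'\le s$, the configurations with $h=0$ and $h=s'\delta_\ell$ can be coupled at expected distance $s'N$. Apply \eqref{eq:stable} and \eqref{eq:jump} with $\delta=\sqrt s$, and integrate \eqref{eq:der} in $s'$. This yields
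\[
\Big|\frac{V^B(t,s\delta_\ell)-V^B(t,0)}s-G_\mu(\ell)\Big|\le C\big(\Delta(\sqrt s)+\sqrt s\big).
\]
So $G_\mu$ depends neither on the limit point nor on $(\tau_N)$. Its values at the fields $1-a(1-n)$ determine all moments of $x(o)$, and hence $\mu$. Call this measure $\mu^*$.

With $\tau_N=t_N$, Lemma~\ref{lem:cavity} shows that $\mu^*$ is a fixed point and that $a_N(B)\to\cb^B_{t,0}(\mu^*)$. The Ces\`aro limit of $a_N(B)$ is $V^B(t,0)$, so $\mu^*$ is optimal. With $\tau_N=t$, the convergence of the Gibbs law follows from \eqref{eq:factor} and exchangeability.
\end{proof}

The spontaneous magnetization is described by $m^*=\lim_{B\downarrow0}\limsup_N\E\la\bar n\ra$. By convexity, $m^*$ is the right derivative of $V^B(t,0)$ at $B=0$.

\begin{proposition}\label{prop:mag}
$m^*$ is the maximum of $\mg(\mu)$ over the optimal fixed points of $\Gamma_{t,0}$.
\end{proposition}

\begin{proof}
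We omit $(t,0)$. For every $\nu$ we have $\Gamma\nu\preceq\Gamma^B\nu$, and $\cb^B(\nu)$ is convex in $B$ with derivative $\mg(\Gamma^B\nu)$. Let $\mu$ and $\mu_B$ be optimal at $0$ and at $B$. Lemma~\ref{lem:iter} gives $V^B\ge\cb^B(\mu)$ and $V\ge\cb(\mu_B)$. Hence
\[
B\,\mg(\mu)\le V^B-V\le B\,\mg(\mu_B).
\]
Limit points of $\mu_B$ as $B\downarrow0$ are optimal at $0$, and the claim follows.
\end{proof}

We finish with the Potts model of Remark~\ref{rem:potts} at $B=0$, where $z\equiv0$ is a fixed point that we call trivial. A discontinuous transition was predicted in \cite{DGM}.

\begin{theorem}\label{thm:potts}
Let $q\ge3$ and $t>1$. There is a smallest $\beta_c\in(0,\infty)$ at which some nontrivial fixed point has a Bethe value at least that of the trivial one. We have $m^*=1/q$ for $\beta<\beta_c$, and $m^*>1/q$ for $\beta\ge\beta_c$. The limiting free energy is not differentiable at $\beta_c$.
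\end{theorem}

\begin{proof}
By Assumption~\ref{hyp:ferro}(i), $m^*$ is nondecreasing in $\beta$. By Proposition~\ref{prop:mag}, $m^*>1/q$ exactly when a nontrivial fixed point is optimal. Let $\beta_c$ be the infimum of such $\beta$. In the variable $y=\log\frac{1+(q-1)z}{1-z}$, the fixed point equation reads
\[
y\overset{d}{=}\sum_{j\le D}f_\beta(y_j),\qquad
f_\beta(y)=\log\frac{1+(q-1)\lambda z}{1-\lambda z}=\log\frac{e^{\beta+y}+q-1}{e^y+e^\beta+q-2}.
\]
For $\beta>0$, direct differentiation gives $0\le f_\beta\le\beta$ and $0<f_\beta'<1$ on $[0,\infty)$, and
\[
f_\beta'(0)=\lambda,\qquad f_\beta''(0)=\frac{\lambda(q-2)}{e^\beta+q-1}>0.
\]
Also $0\le\pl_\beta f_\beta(y)\le Cy$, where $C$ is locally bounded in $\beta\ge0$.

\emph{Step 1: $0<\beta_c<\infty$.} For small $\beta$, a fixed point satisfies $\E y\le tC\beta\,\E y<\infty$, so it is trivial. As $\beta\to\infty$, the trivial value is $\beta t/2+(1-t/2)\log q+o(1)$. Colorings which are constant on each component show that the free energy is at least $\beta t/2+c\log q$, where $c$ is the limiting number of components per vertex. For $t>1$ one has $c>1-t/2$ \cite{ER}. So the trivial fixed point is not optimal for large $\beta$.

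\emph{Step 2: A nontrivial fixed point is optimal at $\beta_c$.} Take nontrivial optimal fixed points at $\beta_j\downarrow\beta_c$. Their limit points are optimal at $\beta_c$, because the free energy is continuous in $\beta$. Suppose that a subsequence converges to the trivial one. Write $a=f_{\beta_j}(y)$ and $\ep=\E a$, so that $0<\ep\to0$. Let $a'$ be an independent copy of $a$. If $g(0)=0$ and $g',g'',g'''$ are bounded, Taylor's formula in the Poisson mean gives
\begin{equation}\label{eq:taylor}
\E g(y)=t\,\E g(a)+\frac{t^2}2\,\E\big[g(a+a')-g(a)-g(a')\big]+O(\ep^3).
\end{equation}
Indeed, the third derivative in the mean is an expected third difference of $g$, which is bounded by $\|g'''\|\ep^3$.

Let $f$ and $\lambda$ correspond to $\beta_c$. By Koenigs' theorem \cite[Theorem 8.2]{milnor}, there is an analytic $\phi$ near zero with $\phi(0)=0$, $\phi'(0)=1$ and $\phi\circ f=\lambda\phi$. The iterates of $f$ tend to zero uniformly. So this relation extends $\phi$ to a strictly increasing function on $[0,\infty)$, bounded together with each of its derivatives. Differentiating the relation twice gives $\phi''(0)=f''(0)/(\lambda-\lambda^2)>0$.

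For $r=1,2$ we have $\phi(a)^r=\lambda^r\phi(y)^r+O((\beta_j-\beta_c)y)$, and $\E y=t\ep$. By \eqref{eq:taylor},
\[
(1-t\lambda^r)\,\E\phi(a)^r=o(\ep).
\]
Since $a$ is bounded, $\phi(a)$ is comparable to $a$. The case $r=1$ forces $t\lambda=1$, and the case $r=2$ then gives $\E a^2=o(\ep)$. Next,
\[
\phi(a+a')-\phi(a)-\phi(a')=\phi''(0)\,aa'+O\big(aa'(a+a')\big).
\]
Using $f_{\beta_j}\ge f$ and \eqref{eq:taylor} once more, we find
\[
\E\phi(a)\ge\lambda\,\E\phi(y)=\E\phi(a)+\frac{\lambda t^2}2\big(\phi''(0)+o(1)\big)\ep^2,
\]
which is impossible. So a nontrivial fixed point $\mu$ is optimal at $\beta_c$.

\emph{Step 3: The corner.} For $\beta\le\beta_c$ the free energy is the trivial value. For $\beta>\beta_c$ we have $\mu\preceq\Gamma\mu$, since $f_\beta\ge f_{\beta_c}$. By Lemma~\ref{lem:iter}, the free energy is then at least the Bethe functional at $\mu$. At a fixed point, the $\beta$-derivative of $\psi(tL(\mu))$ is $t\,\pl_\beta Q(\mu)$, so that of $\cb(\mu)$ is $\frac t2\pl_\beta Q(\mu)$. The right derivative of the free energy at $\beta_c$ therefore exceeds the left one by at least
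\[
\frac t2\,\pl_\beta\,\E\log\big(1+(q-1)\lambda z_1z_2\big)>0,
\]
where $z_1,z_2$ are independent with law $\mu$.
\end{proof}

\end{document}
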